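# KPZ exponents for the stochastic Burgers equation with smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the KPZ and stochastic Burgers equations on the line, driven by Gaussian noise that is white in time and smooth in space, with fixed strength and correlation length. No exact formula or explicit invariant measure is known for this model. We prove that the height fluctuates on scale $t^{1/3}$, that the directed polymer wanders on scale $t^{2/3}$, and that stationary solutions are diffusive in space. The viscous shocks of Dunlap and Ryzhik fluctuate on scale $t^{1/3}$ for constant outer data and $t^{1/2}$ for stationary outer data. The upper bounds hold for every even, compactly supported mollifier. Matching lower bounds hold when the noise covariance is unimodal.

## 1. Introduction

Let $\xi$ be space-time white noise, and let $\rho\in C_c^\infty(\mathbb R)$ be even and nonzero. Put $\eta=\rho*\xi$ (convolution in space) and $R=\rho*\rho$. If $Z$ solves the Itô equation $\partial_tZ=\frac12\partial_x^2Z+Z\eta$, then $h=\log Z$ and $u=-\partial_xh$ solve

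$$\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2-\tfrac12R(0)+\eta,\qquad \partial_tu=\tfrac12\partial_x^2u-\tfrac12\partial_x(u^2)-\partial_x\eta .$$

Our lower bounds use the condition

**(U)** $R$ is nonincreasing on $[0,\infty)$.

It holds whenever $\rho$ is nonincreasing on $[0,\infty)$, whatever its amplitude and width. Constants $c,C>0$ depend only on $\rho$ and on any indicated subscripts. In statements about shocks they may also depend on the two means.

We use the following result of Dunlap, Graham and Ryzhik [DGR]. Start Burgers solutions from constants $a_1,\dots,a_n$, with the same noise. As $t\to\infty$ they converge jointly in law, in the locally uniform topology, to a measure $\nu_{a_1,\dots,a_n}$. This measure is invariant under the dynamics and under translations. Its components have means $a_i$ and are ordered like their means.

### Results

We consider three initial conditions:

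- *flat:* $h(0,\cdot)=0$;
- *narrow wedge:* $Z(0,\cdot)=\delta_0$;
- *stationary:* $h(0,x)=-\int_0^xv$, with $v\sim\nu_0$ independent of the noise.

**Theorem 1 (height).** There is $\lambda\in\mathbb R$ such that, for each of the three initial conditions,
$$\mathbb E\,(h(t,0)-\lambda t)^2\le Ct^{2/3},\qquad t\ge1 .$$
Under (U), for each of them and all large $t$,
$$\operatorname{Var}h(t,0)\ge ct^{2/3}.$$
For flat data, $\mathbb P(|h(t,0)-\lambda t|\ge st^{1/3})\le Ce^{-cs^{3/2}}$ for all $s\ge0$ and $t\ge1$.

**Theorem 2 (polymer).** Let $\mathbf P$ be the law of the point-to-line polymer of length $t\ge1$ from the origin, averaged over the noise (see Section 2). Then
$$\mathbf P(|X_t|\ge st^{2/3})\le C\exp\big(-cs^2\min\{s,t^{1/3}\}\big),\qquad s\ge0 .$$
Under (U), $\mathbf E|X_t|\ge ct^{2/3}$ for all large $t$.

**Theorem 3 (stationary solutions).** If $v\sim\nu_a$, then
$$\mathbb E\exp\Big(k\int_0^x(v-a)\Big)\le e^{Ck^2|x|},\qquad |k|\le2,\ x\in\mathbb R .$$
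Under (U), $c|x|\le\operatorname{Var}\int_0^xv\le C|x|$ for all large $|x|$.

Now fix $a_B<a_T$, and put $\alpha=a_T-a_B$ and $\bar a=(a_B+a_T)/2$. Given solutions $u_B<u_T$, let $h_B,h_T$ be the corresponding heights, with $h_B(0,0)=h_T(0,0)=0$. The viscous shock of Dunlap and Ryzhik [DR] is $-\partial_x\log(e^{h_B}+e^{h_T})$. Its position $b_t$ is the zero of the increasing function $h_B(t,\cdot)-h_T(t,\cdot)$ [DR, Lemma 3.1]. They proved that the measure
$$d\hat\nu=\alpha^{-1}(v_T-v_B)(0)\,d\nu_{a_B,a_T}$$
is invariant in the frame of the shock, and they left open the size of the fluctuations of $b_t$.

**Theorem 4 (shocks).**

(a) If $(u_B,u_T)(0,\cdot)=(a_B,a_T)$, then $\mathbb Eb_t=\bar at$ and
$$\operatorname{Var}b_t=2\alpha^{-2}\operatorname{Var}h^{\rm flat}(t,0)+O(1).$$
Under (U) this is of order $t^{2/3}$.

(b) If $(u_B,u_T)(0,\cdot)=(v_B,v_T)$ has law $\nu_{a_B,a_T}$ or $\hat\nu$, put
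$$N_t=\frac1\alpha\Big(\int_{-\alpha t/2}^0(v_T-a_T)+\int_0^{\alpha t/2}(v_B-a_B)\Big).$$
Then $t^{-1/3}(b_t-\bar at-N_t)$ and $t^{-1/2}(b_t-\bar at)$ are tight over $t\ge1$. Under (U), $\inf_{m\in\mathbb R}\mathbb P(|b_t-m|\ge c\sqrt t)\ge c$ for all large $t$.

We do not identify the limiting distributions, and we do not know how to remove (U) from the lower bounds.

### Previous results

The exponents $1/3$ and $2/3$ are the basic prediction of [KPZ]; see [BK] for the conjectures on randomly forced Burgers equations. The exponents are known for space-time white noise [BQS, ACQ], for solvable polymers such as [Se], and for some non-solvable systems with product invariant measures [BKS, LNS]. For white noise, Dunlap and Sorensen [DS] found the limit laws of the shock position. Theorem 4(b) is an analogue of a theorem of Ferrari and Fontes [FF] for the exclusion process. All these proofs use exact formulas or explicit invariant measures.

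For the present model, the wandering exponent was known to lie between $3/5$ [BTV] and $3/4$ ([La], following [Me]). The Poincaré inequality gives $\operatorname{Var}h^{\rm flat}(t,0)\le R(0)t$, and we know of no previous improvement of this power. The large-scale spatial correlations of $\nu_a$ were raised as an open question in [DGR]. For comparison, in rotationally invariant first passage percolation the variance bound $n/\log n$ was improved only recently [BSS].

To our knowledge, Theorems 1 and 2 are the first proof of the KPZ exponents, at fixed parameters, for a model with no known exact formula or explicit invariant measure.

### Method

We start from an idea of Gu and Quastel [GQ]. Gaussian integration by parts expresses spatial correlations of $h$ through an antisymmetric functional of two polymers, and the contribution after their first meeting cancels. In solvable models this approach gives exact identities [GQ, RSZZ, GQX, Zh].

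For smooth noise, one is left with the time that two polymers spend close together before they meet. Our main new estimate, Proposition 8, bounds the mean of this time uniformly in their length and initial separation. To prove it, we switch off the noise in a time slab of length three. We then use an inequality for two Brownian motions with an *arbitrary* common terminal weight (Lemma 6). Because the weight is arbitrary, we need no information about the environment near the meeting point.

## 2. Polymers and integration by parts

Fix $t>0$ and reverse the noise on $[0,t]$, which preserves its law. For a continuous path $X$ and an interval $I$, put
$$w_I(X)=\exp\Big(\int_I\int_{\mathbb R}\rho(X_s-y)\,\xi(ds,dy)-\tfrac12R(0)|I|\Big),\qquad w=w_{[0,t]} .$$
Let $\mathsf P_x,\mathsf E_x$ refer to Brownian motion on $[0,\infty)$ started at $x$. By the Feynman–Kac formula, the height at time $t$ with initial data $\phi$, and the associated polymer measure, are
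$$H^\phi(x)=\log\mathsf E_x[w(X)e^{\phi(X_t)}],\qquad dQ^\phi_x=w(X)e^{\phi(X_t)-H^\phi(x)}\,d\mathsf P_x .$$
We write $H,Q_x$ when $\phi=0$, and $H^\theta,Q^\theta_x$ when $\phi(y)=\theta y$. Set $\mathbf P=\mathbb EQ_0$. After time $t$ the polymer is a free Brownian motion. Let $\mathcal Z(x,y)$ be the positive continuous kernel with $e^{H^\phi(x)}=\int\mathcal Z(x,y)e^{\phi(y)}dy$.

We use three standard facts.

**Moments.** Let $\mu$ be a probability measure on single paths or pairs of paths, independent of the noise in $I$. Let $U=\mu(\prod_jw_I(X^j))$. Jensen's inequality gives
$$\mathbb EU^p\le e^{Cp^2|I|},\qquad |p|\ge1, \tag{2.1}$$
uniformly in $\mu$.

**Shear.** For $t'\ge t$, the Cameron–Martin formula gives
$$\log\mathsf E_x[we^{\theta X_{t'}}]=\theta x+\tfrac12\theta^2t'+\tilde H(x), \tag{2.2}$$
where $\tilde H$ is built from the white noise $\xi(s,y+\theta s)$. Likewise, under $Q_x^\theta$ the path $(X_s-\theta s)_{s\le t}$ is the flat polymer in this sheared noise. Markov's inequality with $\theta=\pm r/t'$ yields, for $r\ge0$,
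$$Q_0(\pm X_{t'}\ge r)\le\exp\big(-r^2/(2t')+\zeta\big), \tag{2.3}$$
where $\zeta=\tilde H(0)-H(0)$ is a difference of two variables with the law of $H(0)$.

**Switching.** Let $\tau$ be the first meeting time of two paths $X,X'$. Exchanging them after $\tau$ preserves $\mathsf P_x\otimes\mathsf P_{x'}$. It also preserves $\rho(X_s-y)+\rho(X'_s-y)$, and hence $w(X)w(X')$. So it preserves $Q_x\otimes Q_{x'}$. Since paths with reversed endpoints must meet, it also gives the Karlin–McGregor inequality
$$\mathcal Z(x,y')\mathcal Z(x',y)\le\mathcal Z(x,y)\mathcal Z(x',y'),\qquad x\le x',\ y\le y'. \tag{2.4}$$

For $x>0$, let $(X,X')$ have law $\mathcal Q=Q_0\otimes Q_x$. Put
$$D=X'-X,\qquad \psi=-R',\qquad \Delta_x=H(x)-H(0),\qquad \Gamma_x=\mathcal Q\int_0^{t\wedge\tau}\psi(D_s)\,ds .$$

**Lemma 5** (after [GQ]). For $f(y)=y^2$ and for $f(y)=e^{ky}$,
$$\mathbb Ef(\Delta_x)=f(0)+\int_0^x\mathbb E[f''(\Delta_y)\Gamma_y]\,dy .$$

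*Proof.* The map $x\mapsto e^{H(x)}=\mathsf E_0w(x+X)$ is $C^1$ into every $L^p$, $p<\infty$. By (2.1), all variables below have moments of every order. Differentiating gives
$$\frac d{dx}\mathbb Ef(\Delta_x)=\mathsf E_x\,\mathbb E\Big[f'(\Delta_x)e^{-H(x)}w(X')\int_0^t\!\!\int\rho'(X'_s-y)\,\xi(ds,dy)\Big],$$
where $\mathsf E_x$ averages over $X'$. Fix $X'$ and integrate by parts in $\xi$.

Put $K(X',Y)=\int_0^tR'(X'_s-Y_s)\,ds$, which is bounded and antisymmetric. In the direction $\rho'(X'_s-y)$, the derivative of $\log w(Y)$ is $K(X',Y)$. So the derivative of $w(X')$ is zero, and that of $H(z)$ is $Q_zK(X',\cdot)$. The display therefore equals
$$\mathbb E\big[(f''-f')(\Delta_x)\,(Q_x\otimes Q_x)K-f''(\Delta_x)\,(Q_x\otimes Q_0)K\big].$$
The first term vanishes by antisymmetry. In the second, $-(Q_x\otimes Q_0)K=\mathcal Q\int_0^t\psi(D_s)\,ds$. Switching changes the sign of $D$ after $\tau$, and $\psi$ is odd, so this equals $\Gamma_x$. ∎

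## 3. The time spent close together before meeting

### A uniform Brownian inequality

Let $g>0$ be measurable, with $\int g(y)e^{-(y-m)^2/6}dy<\infty$ for every $m$. Take independent Brownian motions $X,X'$ on $[0,3]$ with deterministic starting points and $X'_0-X_0=a>0$. Let $\Pi$ be their law after weighting by $g(X_3)g(X'_3)$ and normalizing.

**Lemma 6.** The following hold with constants independent of $g$ and of the starting points.

(a) For $r>0$, $\ \Pi\int_1^2\mathbf 1_{\{|D_s|\le r\}}ds\le C_r\,\Pi(\tau\le3)$.

(b) Under (U), for $\varepsilon>0$,
$$\Pi(1<\tau\le2)\le C_\varepsilon\,\Pi\int_1^2\mathbf 1_{\{s<\tau\}}\psi(D_s)\,ds+\varepsilon\,\Pi(\tau\le3).$$

(c) For $r>0$, $\ \Pi(\min_{s\le1}D_s\le r)\le C_re^{-ca^2}$.

*Proof.* Let $m_0=(X_0+X'_0)/2$ and $\tilde g(y)=g(y)e^{-(y-m_0)^2/6}$, so that $\tilde g\in L^1$. Define
$$F(z)=\int\tilde g(m-z/2)\,\tilde g(m+z/2)\,dm .$$
This function is even, nonnegative and integrable. Its Fourier transform is $|\widehat{\tilde g}|^2\ge0$.

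Before weighting, $D$ and $(X+X')/2$ are independent Brownian motions with variances $2$ and $1/2$ per unit time. Integrate out the second one. After multiplying $g$ by a constant, we obtain
$$\Pi(D_3\in dz)=e^{az/6}F(z)\,dz .$$
Given $D_3=z$, the process $D$ is an unweighted Brownian bridge from $a$ to $z$, with variance parameter $2$. Call its law $\mathsf B_z$. Since $\mathsf B_z(\tau\le3)=e^{-a\max(z,0)/3}$,
$$\Pi(\tau\le3)=\int e^{-a|z|/6}F(z)\,dz .$$

Put $b=(1+a)/6$. The Fourier transform of $e^{-b|z|}$ is
$$\frac{2b}{b^2+\omega^2}\ge\frac{2}{b(1+36\omega^2)} .$$
This is at least $c/(1+a)$ times the Fourier transform of $e^{-z^2/30}$. Because $\hat F\ge0$, Parseval's identity gives
$$\int e^{-z^2/30}F(z)\,dz\le C(1+a)\int e^{-b|z|}F(z)\,dz\le C(1+a)\,\Pi(\tau\le3).$$
Hence
$$\int e^{-(a^2+z^2)/30}F(z)\,dz\le C\,\Pi(\tau\le3). \tag{3.1}$$

Let $\beta_s(y)$ be the density of $D_s$ under $\mathsf B_z$, and put $\sigma=s/3$. This Gaussian density has variance $6\sigma(1-\sigma)$ and exponent
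$$-\frac{(1-\sigma)(a-y)^2}{12\sigma}-\frac{\sigma(z-y)^2}{12(1-\sigma)}-\frac{(a-y)(z-y)}6 .$$
For $s\in[1,2]$, the first two coefficients are at least $1/24$. Therefore
$$e^{az/6}\beta_s(y)\le C_re^{-(a^2+z^2)/25},\qquad s\in[1,2],\ |y|\le r. \tag{3.2}$$
Part (a) follows from (3.1) and (3.2).

For (b), the density of $\tau$ under $\mathsf B_z$ is $(a/s)\beta_s(0)$. So (3.2) gives
$$e^{az/6}\,\mathsf B_z(1<\tau\le2)\le Ca\,e^{-(a^2+z^2)/25}.$$
By (3.1), for $L=L(\varepsilon)$ large, the values of $z$ with $a^2+z^2>L$ contribute at most $\varepsilon\,\Pi(\tau\le3)$. If $a^2+z^2\le L$, then $\mathsf B_z(1<\tau\le2)\le C_La$, while
$$\mathsf B_z\int_1^2\mathbf 1_{\{s<\tau\}}\psi(D_s)\,ds=\int_1^2\!\!\int_0^\infty\psi(y)(1-e^{-ay/s})\beta_s(y)\,dy\,ds\ge c_La .$$
Here we used that $\psi$ is nonnegative and not identically zero on $(0,\infty)$. This proves (b).

For (c), evenness of $F$ gives $\Pi(D_3\le-a)\le e^{-a^2/3}$. If $z>-a$, the mean of the bridge is at least $a/3$ on $[0,1]$. The Gaussian tail of the maximum of the centered bridge finishes the proof. ∎

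### Switching off the noise

For an integer $n\ge0$, let $I=[n,n+3]\cap[0,t]$. Define $Q_x^{(n)}$, $\mathcal Q^{(n)}$ and $\Delta^{(n)}_x$ by replacing $w$ with $w/w_I$.

**Lemma 7.** For every bounded functional $A\ge0$ of the two paths, and $|k|\le2$,
$$c\,\mathbb E\big[e^{k\Delta_x^{(n)}}\mathcal Q^{(n)}A\big]\le\mathbb E\big[e^{k\Delta_x}\mathcal QA\big]\le C\,\mathbb E\big[e^{k\Delta_x^{(n)}}\mathcal Q^{(n)}A\big].$$

*Proof.* Condition on the noise outside $I$. We may assume $\mathcal Q^{(n)}A>0$. Put
$$U_z=Q^{(n)}_zw_I,\qquad U_A=\frac{\mathcal Q^{(n)}[A\,w_I(X)w_I(X')]}{\mathcal Q^{(n)}A}.$$
Then $e^{k\Delta_x}\mathcal QA=Y\,e^{k\Delta_x^{(n)}}\mathcal Q^{(n)}A$, where $Y=U_AU_x^{k-1}U_0^{-k-1}$. By (2.1) and Hölder's inequality, the conditional means of $Y$ and $1/Y$ are at most $C$. By Jensen's inequality, that of $Y$ is then at least $1/C$. ∎

**Proposition 8.**

(i) For all $t,x,r>0$ and $|k|\le2$,
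$$\mathbb E\Big[e^{k\Delta_x}\mathcal Q\int_0^{t\wedge\tau}\mathbf 1_{\{D_s\le r\}}ds\Big]\le C_r\,\mathbb E\Big[e^{k\Delta_x}\big(\mathcal Q(\tau\le t+2)+e^{-cx^2}\big)\Big].$$
Consequently,
$$\mathbb E\big[e^{k\Delta_x}|\Gamma_x|\big]\le C\,\mathbb E\Big[e^{k\Delta_x}\big(\mathcal Q(\tau\le t+2)+e^{-cx^2}\big)\Big]. \tag{3.3}$$

(ii) Under (U), $\Gamma_x\ge0$, and there is $x_1$ such that $\liminf_{t\to\infty}\mathbb E\Gamma_x\ge c$ for every $x\ge x_1$.

*Proof.* Under $\mathcal Q^{(n)}$, condition on the paths up to time $n$, on the event $\tau>n$. On $[n,n+3]$ the pair then has a law $\Pi$ as in Lemma 6. Its weight $g(y)$ is the partition function from $(n+3,y)$ to time $t$, with $g=1$ if $n+3\ge t$. Since $\mathbb Eg(y)=1$, the integrability condition holds almost surely.

(i) Lemma 6(a) gives
$$\mathcal Q^{(n)}\int_{n+1}^{n+2}\mathbf 1_{\{s<\tau,\,D_s\le r\}}ds\le C_r\,\mathcal Q^{(n)}(n<\tau\le n+3).$$
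Multiply by $e^{k\Delta_x^{(n)}}$, take expectations, and apply Lemma 7 to both sides. Now sum over $0\le n<t-1$. Each value of $\tau$ is counted at most three times, so this handles $s\in[1,t]$. For $s\le1$, use Lemma 6(c) and Lemma 7 with $n=0$. Finally, (3.3) follows because $\psi$ is bounded and compactly supported.

(ii) Nonnegativity holds because $D_s>0$ before $\tau$. We next show that the polymers meet with probability tending to one.

Translation invariance gives $\mathbb E\mathcal QD_s=x$, and switching gives $\mathbb E\mathcal Q[D_s;\tau\le s]=0$. Hence $\mathbb E\mathcal Q(\tau>s,\,D_s>r)\le x/r$. Average over $s\in[0,\lfloor t\rfloor]$ and use (i) with $k=0$:
$$\mathbb E\mathcal Q(\tau>\lfloor t\rfloor)\le\frac xr+\frac{C_r}{\lfloor t\rfloor}.$$
As $r$ is arbitrary, the left side tends to zero when $t\to\infty$. Also, by Lemmas 6(c) and 7, $\mathbb E\mathcal Q(\tau\le1)\le Ce^{-cx^2}\le1/4$ for $x\ge x_1$.

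Transfer Lemma 6(b) through Lemma 7 as in (i), and sum over $0\le n\le\lfloor t\rfloor-2$. This gives
$$\mathbb E\mathcal Q(1<\tau\le\lfloor t\rfloor)\le C_\varepsilon\,\mathbb E\Gamma_x+C\varepsilon .$$
Choose $\varepsilon$ with $C\varepsilon\le1/4$ and let $t\to\infty$. ∎

## 4. Spatial increments: proof of Theorem 3

By (3.3), $\mathbb E[e^{k\Delta_x}|\Gamma_x|]\le C_*\mathbb Ee^{k\Delta_x}$ for a constant $C_*$. Lemma 5, Grönwall's inequality and spatial stationarity give, for every $t>0$,
$$\mathbb Ee^{k(H(x)-H(y))}\le e^{C_*k^2|x-y|},\qquad |k|\le2. \tag{4.1}$$

Call a random continuous function $\phi$ *diffusive* if $\phi(0)=0$ and its increments satisfy (4.1). Taking $k=\pm(1+|x-y|)^{-1/2}$ shows that then
$$\|\phi(x)-\phi(y)\|_p\le C_p(1+|x-y|)^{1/2}. \tag{4.2}$$

Let $\phi_*(x)=-\int_0^xv$ with $v\sim\nu_0$. By [DGR], $H-H(0)$ converges in law to $\phi_*$ as $t\to\infty$. Fatou's lemma shows that $\phi_*$ is diffusive, and (4.2) gives convergence of moments. Under (U), Lemma 5, Proposition 8(ii) and Fatou's lemma yield
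$$\mathbb E\phi_*(x)^2=\lim_{t\to\infty}2\int_0^x\mathbb E\Gamma_y\,dy\ge c(x-x_1).$$
This proves Theorem 3 for $a=0$. The shear identity (2.2) gives every $a$. ∎

We record two consequences of these estimates for later use.

First, $\phi_*(x)$ is centered. So under (U), for large $x$ and every $m$, the variable $\phi_*(x)-m$ has second moment at least $c(x+m^2)$ and fourth moment at most $C(x+m^2)^2$. The Paley–Zygmund inequality gives $\kappa>0$ such that
$$\inf_m\mathbb P\big(|\phi_*(x)-m|\ge2\kappa\sqrt x\big)\ge2\kappa\qquad\text{for all large }x. \tag{4.3}$$

Second, let $\phi$ be diffusive, let $L\ge1$, and let $\mu$ be a probability measure on $[-L,L]$ that is independent of $\phi$. Then
$$\Big\|\max_{n\in\mathbb Z,\,|n|\le L+1}|\phi(n)|\Big\|_4\le C\sqrt L,\qquad \|\log\mu(e^\phi)\|_4\le C\sqrt L. \tag{4.4}$$
The first bound is dyadic chaining. With $2^m\asymp L$, the largest dyadic increment of length $2^i$ has $L^4$ norm at most $C2^{(m-i)/4}2^{i/2}$ by (4.2), and we sum over $0\le i\le m$. For the second bound, use
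$$\mu(\phi)\le\log\mu(e^\phi)\le\max_{|n|\le L+1}\phi(n)+\log\int e^{\phi(y)-\phi(\lfloor y\rfloor)}\mu(dy),$$
and note that the last integral has mean at most $C$.

## 5. Upper bounds for flat data

From now on $t\ge1$ and $\ell=t^{2/3}$. Put
$$\Lambda(k)=\log\big(\mathbb Ee^{kH(0)}\,\mathbb Ee^{-kH(0)}\big),\qquad M=\sup_{k\ge t^{-1/3}}\frac{\Lambda(k)}{k^3t}.$$

**Proposition 9.** $M\le C$, uniformly in $t\ge1$.

*Proof.* By (2.1), $\Lambda(k)\le Ck^3t$ for $k\ge1$. In particular, $M$ is finite. Fix $t^{-1/3}\le k\le1$.

The variable $\zeta$ in (2.3) satisfies $\mathbb Ee^{k\zeta}\le e^{\Lambda(2k)/2}$ by Cauchy–Schwarz. Since $q\le q^k$ for $q\in[0,1]$, we get
$$\mathbf P(|X_{t'}|\ge r)\le2\exp\Big(-\frac{kr^2}{6t}+4Mk^3t\Big),\qquad t\le t'\le t+2. \tag{5.1}$$
Switching and translation invariance give
$$\mathbb E\mathcal Q(\tau\le t+2)=2\,\mathbb E\mathcal Q(X_{t+2}>X'_{t+2})\le2\,\mathbf P(|X_{t+2}|\ge x/2). \tag{5.2}$$
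Apply Cauchy–Schwarz in (3.3), and use (4.1) with $2k$, then (5.1) and (5.2). Since $k/t\le1$, the result is
$$\mathbb E\big[e^{k\Delta_x}|\Gamma_x|\big]\le C\exp\big(Ck^2x+2Mk^3t-ckx^2/t\big).$$
For a large enough constant $C_1$, this is at most $Ce^{-k^2x}$ whenever $x\ge L:=C_1(1+\sqrt M)kt$.

Spatial translations of white noise are mixing, so $\mathbb Ee^{k\Delta_x}\to e^{\Lambda(k)}$ as $x\to\infty$. Lemma 5 and (4.1) now give
$$e^{\Lambda(k)}\le\mathbb Ee^{k\Delta_L}+Ck^2\int_L^\infty e^{-k^2x}dx\le e^{C_*k^2L}+C .$$
As $k^3t\ge1$, we conclude that $\Lambda(k)\le C(1+\sqrt M)k^3t$. Taking the supremum gives $M\le C(1+\sqrt M)$, so $M\le C$. ∎

By Jensen's inequality, $\mathbb Ee^{\pm k(H(0)-\mathbb EH(0))}\le e^{Ck^3t}$ for $k\ge t^{-1/3}$. Let $c_0$ be a small constant. For large $s$, take $k=c_0\sqrt s\,t^{-1/3}$ to obtain
$$\mathbb P\big(|H(0)-\mathbb EH(0)|\ge st^{1/3}\big)\le Ce^{-cs^{3/2}}. \tag{5.3}$$
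Next, for $s\ge1/c_0$, take $r=s\ell$ and $k=\min\{1,c_0st^{-1/3}\}$ in (5.1). This proves the upper bound in Theorem 2. Bounded $s$ is covered in both cases by enlarging $C$. In particular,
$$\mathbf P(|X_t|\ge s\ell)\le Ce^{-cs^2},\qquad s\ge0. \tag{5.4}$$

Finally, mixing, Lemma 5, (3.3) and (5.2) give
$$\operatorname{Var}H(0)=\tfrac12\lim_{x\to\infty}\mathbb E\Delta_x^2=\int_0^\infty\mathbb E\Gamma_x\,dx\le C(1+\mathbf E|X_t|). \tag{5.5}$$
This replaces the variance identity of the white-noise theory [BQS, GK]. It shows that the lower bound in Theorem 2 follows from that in Theorem 1.

## 6. Upper bounds for the other initial conditions

**Lemma 10.** If $\phi$ is diffusive and independent of the noise, then
$$\|H^\phi(0)-H(0)\|_2\le Ct^{1/3},\qquad \mathbb EQ_0^\phi(|X_t|\ge J\ell)\le CJ^{-4}\quad(J>0).$$

*Proof.* Let $E_j=\{j\ell\le|X_t|<(j+1)\ell\}$ for $j\ge0$. Bound $Q_0(E_j)$ using (2.3) and (5.3), and apply (4.4) to the law of $X_t$ given $E_j$. This yields
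$$Q_0[e^{\phi(X_t)};E_j]\le\exp\big(t^{1/3}(-j^2/2+Y_j)\big),\qquad Y_j\ge0,\quad\|Y_j\|_4\le C\sqrt{1+j}.$$
By Jensen's inequality, $Q_0e^{\phi(X_t)}\ge\exp(-t^{1/3}Y_*)$, where $Y_*=t^{-1/3}Q_0|\phi(X_t)|$. By (4.2) and (5.4), $\|Y_*\|_4\le C$. Hence
$$\Xi=Y_*+\sup_j\frac{Y_j}{1+j}$$
satisfies $\mathbb E\Xi^4\le C+C\sum_j(1+j)^{-2}\le C$.

Now $H^\phi(0)-H(0)=\log Q_0e^{\phi(X_t)}$. Summing over $j$, with $j\Xi\le j^2/4+\Xi^2$, gives
$$-t^{1/3}\Xi\le H^\phi(0)-H(0)\le C+t^{1/3}(\Xi+\Xi^2).$$
This proves the first claim. For an integer $J\ge1$, on the event $\Xi\le J/12$,
$$Q^\phi_0(|X_t|\ge J\ell)\le\sum_{j\ge J}\exp\big(t^{1/3}(-j^2/2+(2+j)\Xi)\big)\le\sum_{j\ge J}e^{-j^2/4}.$$
The complementary event has probability at most $CJ^{-4}$, which proves the second claim. ∎

**Stationary data.** Apply Lemma 10 with $\phi=\phi_*$. By invariance of $\nu_0$, the mean of the stationary height $h(t,0)$ is additive in $t$. It is locally bounded, by Jensen's inequality and (4.1), so it equals $\lambda t$ for some $\lambda$. Lemma 10 then gives $|\mathbb EH(0)-\lambda t|\le Ct^{1/3}$. With (5.3), this proves the flat and stationary upper bounds in Theorem 1, including the tail bound.

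**A comparison inequality.** Let $G,G'$ be two solutions at time $t$ with the same noise, and let $Q^G,Q^{G'}$ be their polymer measures. For $x\ge0$ and $b\in\mathbb R$,
$$G(x)-G(0)\le G'(x)-G'(0)-\log Q_x^G(X_t\le b)-\log Q_0^{G'}(X_t\ge b). \tag{6.1}$$
Indeed, $q(y)=\mathcal Z(x,y)/\mathcal Z(0,y)$ is nondecreasing by (2.4). So
$$e^{G(0)-G(x)}=Q_x^G\frac1{q(X_t)}\ge\frac{Q_x^G(X_t\le b)}{q(b)},\qquad e^{G'(x)-G'(0)}=Q_0^{G'}q(X_t)\ge q(b)\,Q_0^{G'}(X_t\ge b),$$
and we multiply these. The second identity also shows that $H^\theta(x)-H^\theta(0)$ is nondecreasing in $\theta$.

**Narrow wedge.** Put $S(x)=\log\mathcal Z(x,0)$ and $\hat H=\log\int e^{S}$. By shear invariance, $S(x)+x^2/(2t)$ has the law of $S(0)$. By time reversal, $\hat H$ has the law of $H(0)$, and $e^{S-\hat H}$ has the law of the endpoint density of $Q_0$.

For the upper tail, take $k=t^{-1/3}\le1$. Jensen's inequality and Proposition 9 give
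$$\mathbb Ee^{kS(0)}=\mathbb E\int_0^1e^{k(S(x)+x^2/(2t))}dx\le C\,\mathbb Ee^{k\hat H}\le Ce^{k\lambda t}.$$
Hence $\|(S(0)-\lambda t)_+\|_2\le Ct^{1/3}$.

For the lower tail, let $J\ge1$ and $\theta=Jt^{-1/3}$. By (5.4) and shear invariance, outside an event of probability $Ce^{-cJ^2}$ we have
$$\int_{-J\ell}^{J\ell}e^{S-\hat H}\ge\tfrac12,\qquad Q_0^{\pm\theta}(\pm X_t\ge0)\ge\tfrac12 .$$
When these hold, (6.1) with $b=0$ and its mirror image give
$$e^{\hat H-S(0)}\le4\sum_\pm\int_0^{J\ell}e^{H^{\pm\theta}(\pm x)-H^{\pm\theta}(0)}dx .$$
Each exponent is $\theta x$ plus a diffusive function. By (4.4), the logarithm of the right side is at most $J^2t^{1/3}+Y$, with $\|Y\|_4\le C\sqrt J\,t^{1/3}$. Therefore
$$\mathbb P\big(\hat H-S(0)>2J^2t^{1/3}\big)\le CJ^{-6},$$
and so $\|(\hat H-S(0))_+\|_2\le Ct^{1/3}$. Since $\|\hat H-\lambda t\|_2\le Ct^{1/3}$, this completes the upper bounds in Theorem 1.

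## 7. Lower bounds

Assume (U). We show that the three solutions have nearly equal increments over a small multiple of $\ell$. The comparison with tilted profiles is in the spirit of Cator and Pimentel [CP].

Let $J\ge1$ and $0<\delta\le1$, and put $x=\delta\ell$, $b=2J\ell$ and $\theta=4Jt^{-1/3}$. Let $G$ range over $H$, $S$ and $H^{\phi_*}$. By Lemma 10 and translation and shear invariance, with probability at least $1-CJ^{-4}$,
$$Q_z^G(|X_t|\le b)\ge\tfrac12,\qquad Q_z^{\pm\theta}(\pm X_t\ge b)\ge\tfrac12\qquad\text{for }z\in\{0,x\}.$$
On this event, two applications of (6.1) give, for all three $G$,
$$H^{-\theta}(x)-H^{-\theta}(0)-\log4\le G(x)-G(0)\le H^\theta(x)-H^\theta(0)+\log4 .$$
The difference between the two outer expressions is always nonnegative. By (2.2), its mean is
$$2\theta x+\log16=8J\sqrt\delta\,\sqrt x+\log16 .$$
Choose $J$ large, then $\delta$ small, and apply Markov's inequality. For all large $t$, with probability at least $1-\kappa$, the three increments lie within $\kappa\sqrt x$ of one another. Here $\kappa$ is the constant in (4.3).

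Consider the three variables
$$H(x)-H(0),\qquad \Big(S(x)+\frac{x^2}{2t}\Big)-S(0),\qquad \big(H^{\phi_*}(x)-\phi_*(x)\big)-H^{\phi_*}(0).$$
Each has absolute value at least $\kappa\sqrt x$ with probability at least $\kappa$:

- For the first two, compare with $H^{\phi_*}(x)-H^{\phi_*}(0)$, which has the law of $\phi_*(x)$. Apply (4.3) with $m=0$ and $m=-x^2/(2t)$ respectively.
- For the third, compare with $H(x)-H(0)-\phi_*(x)$. Apply (4.3) conditionally on $H$, which is independent of $\phi_*$.

Each of the three is also a difference of two variables with the law of the corresponding $G(0)$. Hence
$$4\operatorname{Var}G(0)\ge\kappa^3x=\kappa^3\delta\,t^{2/3}.$$
This completes the proof of Theorem 1 and, by (5.5), that of Theorem 2. ∎

## 8. Shocks: proof of Theorem 4

**Lemma 11.** For fixed $\theta\ne\theta'$, uniformly in $t$,
$$|\operatorname{Cov}(H^\theta(x),H^{\theta'}(x'))|\le C_{\theta,\theta'}(1+|x-x'|)^{2/3}.$$

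*Proof.* Let $1\le s\le t$. Under $Q_0$, the path up to time $s$ is a polymer of length $s$ whose terminal data is the log partition function of $[s,t]$. After recentering, this data is diffusive by (4.1), and it is independent of the noise in $[0,s]$. Lemma 10 gives
$$\mathbf P(|X_s|\ge r)\le Cs^{8/3}r^{-4}. \tag{8.1}$$

The Gaussian covariance interpolation formula expresses the covariance as
$$\int_0^1\mathbb E\,\big(Q_x^\theta\otimes Q_{x'}^{\theta',q}\big)\Big[\int_0^tR(X_s-X'_s)\,ds\Big]dq .$$
Here the second polymer uses the white noise $q\xi+\sqrt{1-q^2}\,\xi'$, with $\xi'$ an independent copy of $\xi$.

Put $d_s=|x-x'+(\theta-\theta')s|$. If $R(X_s-X'_s)\ne0$, then one of $|X_s-x-\theta s|$ and $|X'_s-x'-\theta's|$ is at least $d_s/2-C$. By shear invariance and (8.1), the absolute value of the covariance is at most
$$C+C\int_1^\infty\min\{1,\,s^{8/3}d_s^{-4}\}\,ds .$$
With $s_*=|x-x'|/|\theta-\theta'|$ we have $d_s\ge c|s-s_*|$. The range $s\le2s_*+1$ contributes at most $C(1+s_*)^{2/3}$, and the rest contributes at most $C$. ∎

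Put $\Phi(x)=h_B(t,x)-h_T(t,x)$. This function is strictly increasing and vanishes at $b_t$ [DR, Lemmas 2.2 and 3.1].

**Constant data.** Here $\Phi=H^{-a_B}-H^{-a_T}$. By (2.2), $\Phi(x)=\alpha(x-\bar at)+\Psi(x)$, where $\Psi$ is centered and stationary in $x$. Thus
$$\mathbb P(b_t\le x)=\mathbb P(\Phi(x)\ge0)=\mathbb P\big(\bar at-\Psi(0)/\alpha\le x\big).$$
So $b_t$ has the law of $\bar at-\Psi(0)/\alpha$. Lemma 11 gives $\operatorname{Var}\Psi(0)=2\operatorname{Var}H(0)+O(1)$, which proves (a).

**Stationary data.** First take $(v_B,v_T)\sim\nu_{a_B,a_T}$. For $Y\in\{B,T\}$, the function $\phi_Y(x)=-\int_0^x(v_Y-a_Y)$ has the law of $\phi_*$. By shear and translation invariance,
$$h_Y(t,x)=-a_Yx+\tfrac12a_Y^2t+\phi_Y(x-a_Yt)+G_Y(x),$$
where $G_Y(x)$ has the law of the stationary height $h(t,0)$. Since $\alpha N_t=\phi_T(-\alpha t/2)-\phi_B(\alpha t/2)$, Theorem 1 gives
$$\|\Phi(\bar at)+\alpha N_t\|_2\le Ct^{1/3}.$$
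By invariance of $\nu_{a_B,a_T}$, the function $y\mapsto\Phi(\bar at+y)-\Phi(\bar at)-\alpha y$ is a difference of two diffusive functions. So (4.4) gives
$$\Big\|\max_{n\in\mathbb Z,\,|n|\le\ell}\big|\Phi(\bar at+n)-\alpha(n-N_t)\big|\Big\|_2\le Ct^{1/3}.$$
Also $\|N_t\|_4\le C\sqrt t=o(\ell)$ by (4.2). Because $\Phi$ is increasing, $t^{-1/3}(b_t-\bar at-N_t)$ is tight. Hence so is $t^{-1/2}(b_t-\bar at)$.

Next let the time horizon tend to infinity in Lemma 11. The joint convergence from [DGR] and the uniform moment bounds (4.2) give
$$|\operatorname{Cov}(\phi_B(y),\phi_T(y'))|\le C(1+|y|+|y'|)^{2/3}.$$
Under (U), Theorem 3 then yields, for large $t$,
$$\alpha^2\operatorname{Var}N_t=2\,\mathbb E\phi_*(\alpha t/2)^2+O(t^{2/3})\ge ct .$$
As in (4.3), $\inf_m\mathbb P(|N_t-m|\ge c\sqrt t)\ge c$. The first tightness statement passes this bound to $b_t$, with a smaller $c$.

Finally, the joint laws of the initial data and noise under $\hat\nu$ and under $\nu_{a_B,a_T}$ are mutually absolutely continuous, with a density that does not depend on $t$. So a sequence of events has probability tending to zero under one law exactly when it does under the other. Both the tightness statements and the lower bound therefore hold under $\hat\nu$. This proves (b). ∎
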